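\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\diam}{\operatorname{diam}}

\title{On differentiable structures at infinity of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a hyperbolic group whose boundary is a sphere of dimension at least $2$, endowed with an invariant smooth structure compatible with its H\"older structure. We prove that the action is always real analytic, and that the structure is determined by its null sets. We prove that the action on pairs of points is ergodic if and only if it comes from a uniform lattice of a rank one Lie group, with the usual smooth structure on the sphere. No pinching and no invariant geometric structure is assumed.
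\end{abstract}

\section*{Introduction}

\subsection{Goal}

The isometry group of a negatively curved symmetric space acts analytically on the sphere at infinity. Kloeckner classified the ways of gluing this sphere differentiably to the real hyperbolic space \cite{K1}, studied the other spaces of rank one in \cite{K2}, and showed that no such gluing exists for the non-Euclidean spaces of higher rank \cite{K3}.

One would like to know whether differentiability at infinity characterizes the symmetric spaces among all negatively curved spaces with a cocompact group of isometries. Only a discrete group is then given, and the problem is to produce a Lie group.

In the whole paper $\Gamma$ is a hyperbolic group whose boundary $S$ is homeomorphic to a sphere of dimension $d\geqslant2$. Smooth means $C^\infty$.

\begin{defi}\label{Def}
A \emph{smooth structure at infinity} is a smooth structure on $S$ such that $\Gamma$ acts by diffeomorphisms and the identity, from a visual metric to a Riemannian metric, is H\"older continuous. It is \emph{standard} if $\Gamma$ acts properly and cocompactly by isometries on a negatively curved symmetric space $X_0$, and the induced homeomorphism $S\to\partial X_0$ is a diffeomorphism.
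\end{defi}

An element $\gamma$ of infinite order has an attracting fixed point $\gamma^+$ and a repelling one $\gamma^-$. We call an action \emph{dissipative} if some Borel set meets almost every orbit in a finite non-empty set. Our main result concerns two structures, but the case to keep in mind is $\cD=\cD'$.

\begin{theo}\label{MainRigid}
Let $\cD$, $\cD'$ be smooth structures at infinity, with Lebesgue measures $m$, $m'$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\cD$ and $\cD'$ are equal and standard;
\item[(b)] the action of $\Gamma$ on $(S\times S,m'\otimes m)$ is ergodic;
\item[(c)] this action is not dissipative;
\item[(d)] for each $\gamma$ of infinite order, the Jacobian of $\gamma$ at $\gamma^+$ for $\cD$ and its Jacobian at $\gamma^-$ for $\cD'$ have product $1$ in absolute value.
\end{enumerate}
\end{theo}

On the circle, Ghys \cite{Ghys} proved that a smooth boundary action of a surface group is always standard. In higher dimension, the theorem of Benoist, Foulon and Labourie \cite{BFL} applies when the action comes from a contact Anosov flow with smooth foliations. For perturbations of the standard actions, a hypothesis like (b) was considered by Yue \cite{Yue}. Here there is no model to perturb and no contact form, and we do not use \cite{BFL}. The proof rests on the first part of the next result, which needs no ergodic hypothesis.

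\begin{theo}\label{MainAnalytic}
Every smooth structure at infinity contains a real analytic atlas for which $\Gamma$ acts analytically. Two smooth structures at infinity either coincide or have mutually singular Lebesgue measures.
\end{theo}

For compactifications of Riemannian manifolds we recover the metric itself.

\begin{theo}\label{MainMetric}
Let $M$ be a closed negatively curved manifold of dimension at least $3$, $X$ its universal cover and $o\in X$. Then $M$ is locally symmetric if and only if $X\cup\partial X$ has a structure of smooth manifold with boundary such that:
\begin{enumerate}
\item $\pi_1(M)$ acts by diffeomorphisms, and $\partial X$ satisfies the H\"older condition of Definition \ref{Def};
\item for a defining function $\rho$ of the boundary and some $\kappa>0$, the function $\log\rho+\kappa\, d(o,\cdot)$ is bounded on $X$.
\end{enumerate}
\end{theo}

\begin{coro}\label{CoroFlow}
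Let $\phi$ be a smooth volume preserving Anosov flow, orbit equivalent to the geodesic flow of a closed negatively curved manifold of dimension at least $3$. If its weak stable and unstable foliations are smooth, then $\phi$ is smoothly orbit equivalent to the geodesic flow of a locally symmetric manifold.
\end{coro}

\noindent\textbf{Remarks}
\begin{enumerate}
\item We do not know whether a structure can be dissipative on pairs. The analogue of Ghys' theorem with no ergodic hypothesis is therefore not proved here; see \cite{Potrie} for the related question on Anosov flows.
\item Let $\nu$ be a quasi-invariant measure on $S$ such that $\nu\otimes\nu$ is ergodic. If $\nu$ is not singular with respect to $m$, it is absolutely continuous, so (c) holds with $\cD'=\cD$. Thus a non-standard structure would be singular to the hitting measure of every symmetric random walk generating $\Gamma$ \cite{Kaimanovich}.
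\item Theorem \ref{MainRigid} is false in class $C^1$. The Gromov--Thurston manifolds \cite{GT} can be strictly $1/4$-pinched. They then have a $C^1$ structure at infinity \cite{HP}, which is ergodic on pairs.
\item When $d=2$, the solution of Cannon's conjecture \cite{Cannon} identifies the group, but not the smooth structure.
\item Condition 2 of Theorem \ref{MainMetric} holds for all the analytic compactifications of \cite{K1}.
\end{enumerate}

\subsection{Recalls and notations}

\subsubsection{Hyperbolic groups}

We refer to \cite{GH}. Fix a word length $|\cdot|$, and let $(\cdot|\cdot)$ be the Gromov product based at the identity, extended to $\Gamma\cup S$. For some $\delta$ and all $p,q,r\in\Gamma\cup S$, $g\in\Gamma$,
\begin{gather}
(p|r)\geqslant\min\{(p|q),(q|r)\}-\delta,\label{G1}\\
\big|(g^{-1}p|g^{-1}q)-(p|q)-|g|+(g|p)+(g|q)\big|\leqslant\delta.\label{G2}
\end{gather}
A visual metric is comparable to $e^{-\varepsilon(x|y)}$, and $B_n(x)$ is the visual ball of center $x$ and radius $e^{-\varepsilon n}$. Unless they are called visual, the other distances on $S$ are Riemannian. We choose a geodesic ray $(g_n(x))_{n\geqslant0}$ from the identity to $x$, depending measurably on $x$.

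The action on $S$ is minimal, and it is properly discontinuous and cocompact on triples of distinct points. It has the \emph{convergence property}: if $g_n\to\xi$ and $g_n^{-1}\to\eta$, then $g_nx\to\xi$ locally uniformly in $x\neq\eta$. The pairs $(\gamma^-,\gamma^+)$ are dense in the space $S^{(2)}$ of pairs of distinct points. There is a finite set $F\subset\Gamma$ such that for all $g,w$, some $f\in F$ satisfies $|gfw|\geqslant|g|+|w|-O(1)$, see \cite{AL}.

We put
\[U_R(\gamma)=\{x\in S\,;\,(\gamma^{-1}|x)\leqslant R\}.\]
The complement of this set has small diameter when $R$ is large, uniformly in $\gamma$. In the sequel the constants in $C$, $O(1)$ and $\asymp$ may depend on $R$, but not on the points and group elements involved.

Suppose that $\gamma=\gamma_2\gamma_1$ with $|\gamma|=|\gamma_1|+|\gamma_2|$, and that $x\in U_R(\gamma)$. Then \eqref{G1} and \eqref{G2} give
\begin{equation}\label{Split}
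x\in U_{R+\delta}(\gamma_1),\qquad \gamma_1x\in U_{R'}(\gamma_2),\qquad R'=\max\{R-|\gamma_1|,0\}+2\delta.
\end{equation}
By \eqref{G2} and the H\"older condition there is $a>0$, independent of $R$, such that
\begin{equation}\label{Diam}
\diam \gamma U_R(\gamma)\leqslant Ce^{-a|\gamma|}.
\end{equation}

We normalize $m$ and $m'$ to be smooth probability measures. We fix $R_0\geqslant 10\delta$ so large that all the sets $U_{R_0}(\gamma)$ have measure more than $2/3$ for both. The \emph{shadow} of $\gamma$ is $\Sh(\gamma)=\gamma U_{R_0}(\gamma)$. By \eqref{G2},
\begin{equation}\label{Shadow}
B_{n+C}(x)\subset\Sh(g_n(x))\subset B_{n-C}(x),
\end{equation}
and if $y\in\Sh(\gamma)$ then $\gamma$ is at bounded distance from $g_{|\gamma|}(y)$. Hence the shadows of the elements of a given length cover $S$ with bounded multiplicity.

\subsubsection{Three classical theorems}

\emph{Separate analyticity} \cite{Browder}. Let $B(\xi,x)$ be continuous on an open subset of $\R^d\times\R^d$ and smooth in each of its two variables. If $|\partial_x^\alpha B|$ and $|\partial_\xi^\alpha B|$ are bounded by $C^{|\alpha|+1}\alpha!$, with $C$ locally uniform, then $B$ is analytic.

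\smallskip
\emph{The Poincar\'e--Dulac theorem} \cite[\S25]{Arnold}. Let $\gamma$ be a germ of real analytic diffeomorphism at a fixed point, with all eigenvalues of modulus less than $1$. There are real analytic coordinates $x_i$ and weights $\lambda_i>0$ with the following two properties. First, $\gamma$ is a polynomial map commuting with the dilations $x_i\mapsto e^{-\lambda_it}x_i$. Second, on the polynomials of weight $\lambda$, all the eigenvalues of $P\mapsto P\circ\gamma$ have modulus $e^{-\lambda}$.

This is usually stated with holomorphic coordinates. The second property characterizes the polynomials of weight $\lambda$ among all germs. Their space is thus stable under conjugation, and real coordinates can be chosen in these spaces.

\smallskip
\emph{The Bochner--Montgomery theorem} \cite[Chapter V]{MZ}. A locally compact group acting continuously and faithfully by smooth diffeomorphisms on a connected manifold is a Lie group, and the action is smooth.

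\section{Cocycles and cross-ratios}

We fix a smooth structure at infinity. The link between cocycles, periods and cross-ratios is classical \cite{Otal,Ledrappier}. We go through it because we need to control derivatives.

\subsection{Contraction}

Derivatives are read in a fixed finite atlas.

\begin{lemm}\label{Contraction}
There is $\theta<1$ such that for all $k\geqslant1$ and $R$, we have $\|D^k\gamma(x)\|\leqslant C_{k,R}\,\theta^{|\gamma|}$ whenever $x\in U_R(\gamma)$.
\end{lemm}

\begin{proof}
Let $A_n$ be the supremum of $\|D\gamma(x)\|$ for $|\gamma|=n$ and $x\in U_{R_0}(\gamma)$. Let $\beta=\limsup\frac1n\log A_n$ and $\beta'>\beta$. Splitting off $\lceil R\rceil$ letters and using \eqref{Split}, we get $\|D\gamma\|\leqslant Ce^{\beta'|\gamma|}$ on $U_R(\gamma)$, for every $R$.

Write $\gamma=s_n\cdots s_1$ as a geodesic word, and put $\gamma_j=s_j\cdots s_1$. For $k\geqslant2$ the chain rule gives
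\begin{equation}\label{Chain}
D^k\gamma=\sum_{j<n}D(s_n\cdots s_{j+2})\cdot E_j ,
\end{equation}
where $E_j$ is a sum of terms $D^ls_{j+1}(D^{k_1}\gamma_j,\dots,D^{k_l}\gamma_j)$ with $l\geqslant2$ and $k_1+\dots+k_l=k$. By \eqref{Split}, our estimates apply to all the factors.

Suppose that $\beta\geqslant0$. Then \eqref{Chain} gives $\|D^2\gamma\|\leqslant Ce^{2\beta'n}$ on $U_{R_0+\delta}(\gamma)$. By \eqref{G1} this set contains a ball of fixed radius $r_0$ around each $x\in U_{R_0}(\gamma)$. Taylor's formula and \eqref{Diam} give
\[\|D\gamma(x)\|\leqslant C\big(e^{-an}/r+re^{2\beta'n}\big)\qquad(0<r\leqslant r_0).\]
With $r=r_0e^{-(\beta'+a/2)n}$ we obtain $\beta\leqslant\beta'-a/2$, which is false for $\beta'$ close to $\beta$.

Hence $\beta<0$, and this is the case $k=1$. The others follow by induction, since \eqref{Chain} is then bounded by $C\sum_j\theta^{n-j}\theta^{2j}$.
\end{proof}

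We shall assume, as we may, that $\theta\geqslant e^{-a}$.

\subsection{The cross-ratio of a cocycle}

A \emph{smooth cocycle} is a map $c:\Gamma\times S\to\R$, smooth on $S$, such that $c(\gamma_2\gamma_1,x)=c(\gamma_2,\gamma_1x)+c(\gamma_1,x)$. The main example is the logarithm $J(\gamma,x)$ of the Jacobian of $\gamma$ at $x$ with respect to $m$. For $g\in\Gamma$, put
\[u_g(x,y)=c(g^{-1},x)-c(g^{-1},y).\]

\begin{lemm}\label{Limit}
We have $u_g(x,y)=O(1)$ for $x,y\in U_R(g^{-1})$. The function $u_g(x,y)$ and all its derivatives in $(x,y)$ extend continuously to the triples $(g,x,y)$ with $g\in\Gamma\cup S$ and $g\notin\{x,y\}$.
\end{lemm}

\begin{proof}
For a generator $s$ we have
\[u_{hs}(x,y)-u_h(x,y)=c(s^{-1},h^{-1}x)-c(s^{-1},h^{-1}y).\]
By \eqref{Diam} and Lemma \ref{Contraction}, this function and each of its derivatives are $O(\theta^{|h|})$ when $x,y\in U_R(h^{-1})$.

Let now $x,y\in U_R(g^{-1})\cap U_R(g'^{-1})$, and consider the vertices $h$ of a geodesic from $g$ to $g'$. They are at bounded distance from $[1,g]\cup[1,g']$. So $(h|x)$ and $(h|y)$ are bounded, and boundedly many of them have a given length. Moreover $|h|\geqslant(g|g')$. Summing, we see that $u_g-u_{g'}$ and its derivatives are $O(\theta^{(g|g')})$ at $(x,y)$. The first assertion is the case $g'=1$, and the second is Cauchy's criterion.
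\end{proof}

The cocycle identity gives, for $\xi\notin\{x,y\}$,
\begin{equation}\label{Equiv}
u_\xi(x,y)=u_{\gamma\xi}(\gamma x,\gamma y)+c(\gamma,x)-c(\gamma,y).
\end{equation}
Choose a continuous map $\sigma:S\to S$ without fixed point, and put
\begin{gather*}
u(\xi,x)=u_\xi(x,\sigma\xi),\qquad f_{\xi\eta}(x)=u(\xi,x)-u(\eta,x),\\
b_c(\xi,\eta;x,y)=f_{\xi\eta}(x)-f_{\xi\eta}(y)=u_\xi(x,y)-u_\eta(x,y).
\end{gather*}
The \emph{cross-ratio} $b_c$ is defined and continuous when $\{\xi,\eta\}\cap\{x,y\}=\emptyset$. It is $\Gamma$-invariant by \eqref{Equiv}, that is to say
\begin{equation}\label{Permute}
f_{\gamma\xi,\gamma\eta}\circ\gamma=f_{\xi\eta}+\text{constant}.
\end{equation}
Each $f_{\xi\eta}$ is smooth on $S\setminus\{\xi,\eta\}$. Its dependence on $\xi$ and $\eta$ is only known to be continuous.

Define $L_c(\gamma)=-c(\gamma,x)$ for some chosen $x\in U_{R_0}(\gamma)$. By Lemma \ref{Limit}, any point of $U_R(\gamma)$ gives the same value up to $O(1)$. The function $L_c$ is \emph{quasi-additive}:
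\[|\gamma_2\gamma_1|\geqslant|\gamma_1|+|\gamma_2|-O(1)\quad\Longrightarrow\quad L_c(\gamma_2\gamma_1)=L_c(\gamma_1)+L_c(\gamma_2)+O(1).\]
Indeed, take $x\in U_{R_0}(\gamma_1)\cap U_{R_0}(\gamma_2\gamma_1)$. Then $(\gamma_2^{-1}|\gamma_1x)$ is bounded by \eqref{G2}, and we apply the cocycle identity at $x$.

We say that $c$ is \emph{proper} if $L_c(\gamma)\to+\infty$ when $|\gamma|\to\infty$. By Lemma \ref{Contraction}, $J$ is proper.

\begin{lemm}\label{Pole}
If $c$ is proper, then $u(\xi,x)\to+\infty$ when $(\xi,x)$ tends to the diagonal. In particular $u$ is bounded from below.
\end{lemm}

\begin{proof}
Let $y=\sigma\xi$, $n=\lfloor(\xi|x)\rfloor$ and $g=g_n(\xi)$. Apply \eqref{Equiv} with $\gamma=g^{-1}$. By \eqref{G2}, $g^{-1}x$ and $g^{-1}y$ stay away from $g^{-1}\xi$, so the first term on the right is bounded. The products $(g|y)$ and $(g^{-1}|g^{-1}x)$ are bounded too, and $c(g^{-1},x)=-c(g,g^{-1}x)$. Therefore $u(\xi,x)=L_c(g)+L_c(g^{-1})+O(1)$.
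\end{proof}

\subsection{Periods}

The \emph{period} of an element of infinite order is
\[\ell_c(\gamma)=-c(\gamma,\gamma^+)=\lim_{n\to+\infty} L_c(\gamma^n)/n.\]

\begin{lemm}\label{Periods}
Let $c$, $c'$ be smooth cocycles for two smooth structures at infinity.
\begin{enumerate}
\item If $\ell_c=\ell_{c'}$, then $b_c=b_{c'}$.
\item If $\ell_c(\gamma)=\ell_{c'}(\gamma^{-1})$ for all $\gamma$, then $b_c(\xi,\eta;x,y)=b_{c'}(x,y;\xi,\eta)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\gamma_1$, $\gamma_2$ have four distinct fixed points. For large $n$ the element $\gamma_1^n\gamma_2^n$ has an attracting fixed point $z_n$. We have $z_n\to\gamma_1^+$ and $\gamma_2^nz_n\to\gamma_2^+$. The cocycle identity gives
\[\ell_c(\gamma_1^n)+\ell_c(\gamma_2^n)-\ell_c(\gamma_1^n\gamma_2^n)
=u_{\gamma_1^{-n}}(\gamma_2^nz_n,\gamma_1^+)+u_{\gamma_2^{-n}}(z_n,\gamma_2^+),\]
and this tends to $b_c(\gamma_1^-,\gamma_2^-;\gamma_2^+,\gamma_1^+)$. The same computation for $c'$ and the pair $(\gamma_2^{-1},\gamma_1^{-1})$ gives the limit $b_{c'}(\gamma_2^+,\gamma_1^+;\gamma_1^-,\gamma_2^-)$. Both assertions follow by density.
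\end{proof}

\section{Analyticity}

In this section $c$ is a proper smooth cocycle.

\begin{prop}\label{Analytic}
The smooth structure contains an analytic atlas whose coordinates are functions $f_{\xi\eta}$. In these charts
\[|\partial^\alpha f_{\xi\eta}(x)|\leqslant C^{|\alpha|+1}\alpha!\]
with $C$ locally uniform in $(\xi,\eta,x)$, $x\notin\{\xi,\eta\}$. Every homeomorphism of $S$ preserving $b_c$ is analytic for this atlas.
\end{prop}

Up to an error made small by the contraction, a Taylor coefficient of high order of $f_{\xi\eta}$ depends linearly on $df_{\xi\eta}$ when $\xi$ and $\eta$ are close. The punctured sphere is connected, so these local linear maps are nearly equal. The choice of the chart then forces them to nearly vanish.

\subsection{First step: charts}

\begin{lemm}\label{Span}
Let $x\in S$ and let $O\subset S\setminus\{x\}$ be open and non-empty. The covectors $df_{\xi\eta}(x)$ with $\xi,\eta\in O$ span $T_x^*S$.
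\end{lemm}

\begin{proof}
Let $W_x$ be their span when $O=S\setminus\{x\}$. Its dimension is lower semicontinuous and $\Gamma$-invariant, hence equal to a constant $q$ by minimality. Near $x$, the spaces $W_z$ are spanned by the differentials of $q$ of our functions. If $q<d$, the common level set of these functions contains a smooth arc issued from $x$. For $\eta$ outside this arc, $f_{x\eta}$ is constant on the arc deprived of $x$. This contradicts Lemma \ref{Pole}, so $q=d$.

By compactness there is $r_1>0$ such that, at every point $z$, the $\xi,\eta$ at distance at least $r_1$ from $z$ suffice. Now let $O$ be arbitrary, $\xi\in O$ and $\gamma=g_n(\xi)^{-1}$. For large $n$, the set $\gamma(S\setminus O)$ has diameter less than $r_1$ by \eqref{Diam}, and it contains $\gamma x$. So the lemma holds for $(\gamma x,\gamma O)$, and by \eqref{Permute} for $(x,O)$.
\end{proof}

We can therefore choose finitely many smooth charts $\chi_i$ whose components are functions $f_{\xi\eta}$, and compact subsets $V_i$ of their domains whose interiors cover $S$. The points $\xi,\eta$ used in $\chi_i$ are called its \emph{poles}. They lie outside $V_i$.

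For $x\in V_i$ we denote by $T_kf$ the homogeneous part of degree $k$ of the Taylor series of $f$ at $x$ in the chart $\chi_i$. The norm of a polynomial is the sum of the absolute values of its coefficients. For a polynomial map we take the largest norm of a component.

\subsection{Second step: an inequality between Taylor coefficients}

Take any $r>0$ small enough for the following to hold:
\begin{itemize}
\item the poles of $\chi_i$ are at distance at least $r$ from $V_i$;
\item the open balls of radius $r/2$ have connected complement;
\item for all $\xi\neq x$, the images of $\xi$ and $x$ by $g_n(\xi)^{-1}$ are at distance more than $r$ when $n$ is large.
\end{itemize}
The last condition can be met by \eqref{G2}.

Fix $i$ and $x_0\in V_i$. Let $Q$ be the complement of the open ball of center $x_0$ and radius $r/2$. For each $\xi\in Q$ we apply Lemma \ref{Contraction} to $g_n(\xi)^{-1}$ at $x_0$, with $n$ large, and then we use the compactness of $Q$. We obtain finitely many open sets $O_j$ which meet $Q$ and cover it, elements $\gamma_j$, indices $i_j$, and a compact neighborhood $N$ of $x_0$ in $V_i$, disjoint from the closures of the $O_j$. For $x\in N$ they satisfy:
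\begin{itemize}
\item $\gamma_jx$ lies in $V_{i_j}$, at distance at least $r$ from $\gamma_jO_j$;
\item the map $\psi_j=\chi_{i_j}\circ\gamma_j$ satisfies $\|T_1\psi_j\|\leqslant1/4$ at $x$.
\end{itemize}
In each non-empty $O_j\cap O_{j'}$, Lemma \ref{Span} provides $d$ pairs $(\xi,\eta)$ such that the $df_{\xi\eta}(x_0)$ form a basis. We shrink $N$ so that they form a basis at each point of $N$. Since $N$ is disjoint from $Q$, any point at distance at least $r$ from a point of $N$ belongs to $Q$.

We cover each $V_i$ by finitely many such sets $N$. For $k\geqslant2$, let $M_k$ be the supremum of the following numbers:
\begin{itemize}
\item $\|T_kf_{\xi\eta}\|$ at $x\in V_i$, for all $i$ and all $\xi,\eta$ at distance at least $r$ from $x$;
\item $\|T_k\psi_j\|$ at $x\in N$, for the finitely many sets $N$ and their maps $\psi_j$.
\end{itemize}
It is finite by Lemma \ref{Limit}. Consider the formal series $M(t)=\sum_{k\geqslant2}M_kt^k$, and let $\rho_k$ be the coefficient of $t^k$ in $M\big(t/4+M(t)\big)$.

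\begin{lemm}\label{Recursion}
There is $C$ such that $M_k\leqslant C\rho_k$ for all $k\geqslant2$.
\end{lemm}

\begin{proof}
We work at a point $x$ of one of the sets $N$. No constant will depend on $k$ or $x$. For $\xi,\eta\in O_j$, \eqref{Permute} reads
\[f_{\xi\eta}=\big(f_{\gamma_j\xi,\gamma_j\eta}\circ\chi_{i_j}^{-1}\big)\circ\psi_j+\text{constant}.\]
We compose the Taylor series and look at degree $k$. The terms of degree at least $2$ of the outer function contribute a polynomial of norm at most $\rho_k$. Its linear term contributes $df_{\xi\eta}(Y_j)$, where
\[Y_j=(T_1\psi_j)^{-1}\circ T_k\psi_j\]
is a polynomial map which does not depend on $(\xi,\eta)$. Thus
\begin{equation}\label{Local}
\|T_kf_{\xi\eta}-df_{\xi\eta}(Y_j)\|\leqslant\rho_k\qquad(\xi,\eta\in O_j).
\end{equation}

If $O_j$ meets $O_{j'}$, we apply \eqref{Local} to the $d$ pairs chosen in the intersection, and get $\|Y_j-Y_{j'}\|\leqslant C\rho_k$. Since $Q$ is connected, $\|Y_j-Y_1\|\leqslant C\rho_k$ for all $j$.

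Two points of $Q$ are joined by a chain of bounded length in which two consecutive points lie in a same $O_j$. Since $f_{\xi\eta}=f_{\xi\zeta}+f_{\zeta\eta}$, adding the inequalities \eqref{Local} gives
\[\|T_kf_{\xi\eta}-df_{\xi\eta}(Y_1)\|\leqslant C\rho_k\qquad(\xi,\eta\in Q).\]

Apply this to the components of $\chi_i$, whose poles lie in $Q$. In the chart $\chi_i$ they are the coordinate functions, so their terms of degree $k\geqslant2$ vanish. Hence $\|Y_1\|\leqslant C\rho_k$. It follows that $\|T_kf_{\xi\eta}\|\leqslant C\rho_k$ for $\xi,\eta\in Q$, and that $\|T_k\psi_j\|\leqslant\|Y_j\|\leqslant C\rho_k$.
\end{proof}

\subsection{Third step: convergence}

Let $P_n(t)=\sum_{k=2}^nM_kt^k$, with $P_1=0$. The series $M$ has no term of degree less than $2$. So for $k\leqslant n$, $\rho_k$ is also the coefficient of $t^k$ in $P_n(t/4+P_{n-1}(t))$. Lemma \ref{Recursion} then gives
\[P_n(t)\leqslant C\,P_n\big(t/4+P_{n-1}(t)\big)\qquad(t\geqslant0).\]
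Choose $k_0$ such that $C2^{-k_0}\leqslant1/2$, and then $t>0$ such that $2CP_{k_0}(t)\leqslant t/4$. If $P_{n-1}(t)\leqslant t/4$, then
\[P_n(t)\leqslant CP_n(t/2)\leqslant CP_{k_0}(t)+\tfrac12P_n(t),\]
and therefore $P_n(t)\leqslant t/4$. By induction $M_k\leqslant t^{1-k}$ for all $k$.

The number $r$ was arbitrarily small, so this is the estimate of Proposition \ref{Analytic}, in the charts $\chi_i$ restricted to the interiors of the $V_i$. All the $f_{\xi\eta}$ are thus analytic in these charts. In particular the changes of charts are analytic. Finally, if a homeomorphism $h$ preserves $b_c$, the components of $\chi_i\circ h$ are functions $f_{\xi\eta}$ up to constants, so $h$ is analytic. Proposition \ref{Analytic} is proved.

\section{Proof of Theorems \ref{MainRigid}, \ref{MainAnalytic} and \ref{MainMetric}}

\subsection{Main part}

Let $G_c$ be the group of the homeomorphisms of $S$ which preserve $b_c$. It is closed in the homeomorphism group and contains the image of $\Gamma$.

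\begin{lemm}\label{Flow}
Let $c$, $c'$ be proper smooth cocycles for $\cD$, $\cD'$, such that $\ell_c(\gamma)=\ell_{c'}(\gamma^{-1})$ for all $\gamma$ of infinite order. Then $G_c=G_{c'}$, and this group contains a non-trivial continuous flow.
\end{lemm}

Dilations built from Lyapunov exponents also provide symmetries in \cite{BFL} and, at the formal level, in the proof of Katok's entropy conjecture \cite{Katok}. Here analyticity makes them global.

\begin{proof}
By Lemma \ref{Periods} we have $b_c(\xi,\eta;x,y)=b_{c'}(x,y;\xi,\eta)$, so $G_c=G_{c'}$. Fix $\gamma$ of infinite order, and put $\eta=\gamma^-$, $y=\gamma^+$. Let $\Omega$ be the complement of the diagonal in $(S\setminus\{y\})\times(S\setminus\{\eta\})$. It contains $(\eta,y)$, and it is connected because $d\geqslant2$. On $\Omega$, consider
\[B(\xi,x)=b_c(\xi,\eta;x,y)=b_{c'}(x,y;\xi,\eta).\]
We use the analytic structure given by $c$ for the variable $x$, and the one given by $c'$ for the variable $\xi$. Proposition \ref{Analytic} bounds the derivatives of the first expression in $x$, and those of the second in $\xi$. By the theorem on separate analyticity, $B$ is analytic.

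Apply the Poincar\'e--Dulac theorem to $\gamma$ at $y$. The normal form commutes with the dilations, so it is a diffeomorphism of $\R^d$ all of whose orbits tend to $0$. The coordinates $x_i$ therefore extend, by iteration of $\gamma$, to an analytic diffeomorphism $S\setminus\{\eta\}\to\R^d$. This gives a flow $\Delta_t:x_i\mapsto e^{-\lambda_it}x_i$ on $S\setminus\{\eta\}$. In the same way, $\gamma^{-1}$ and the second analytic structure give coordinates $\xi_i$ on $S\setminus\{y\}$, with weights $\mu_i$, and a flow $\Delta'_t:\xi_i\mapsto e^{\mu_it}\xi_i$.

Let $B_{\mu,\lambda}$ be the part of the Taylor series of $B$ at $(\eta,y)$ which has weight $\mu$ in $\xi$ and weight $\lambda$ in $x$. Since $B(\gamma\xi,\gamma x)=B(\xi,x)$, it is fixed by $\gamma$. But on the polynomials with these weights, the eigenvalues of $\gamma$ have modulus $e^{\mu-\lambda}$. So $B_{\mu,\lambda}=0$ unless $\mu=\lambda$. Hence the derivative of $B$ along the flow $(\Delta'_t,\Delta_t)$ vanishes near $(\eta,y)$. By analyticity it vanishes on $\Omega$.

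Thus $B$ is constant along an orbit as long as this orbit stays in $\Omega$. By Lemma \ref{Pole}, $B$ tends to $+\infty$ at each point $(z,z)$ with $z\notin\{\eta,y\}$. So no orbit leaves $\Omega$, in either direction of time, and the diagonal is invariant too. This means that $\Delta_t=\Delta'_t$ on $S\setminus\{\eta,y\}$.

The two flows therefore define a continuous flow on $S$ which preserves $B$. It preserves $b_c$, because on a dense set of quadruples
\[b_c(\xi,\xi';x,x')=B(\xi,x)-B(\xi,x')-B(\xi',x)+B(\xi',x').\qedhere\]
\end{proof}

\subsection{The group of a cross-ratio}

The next argument is of the kind used by Furman \cite{Furman} for locally compact groups containing a given lattice.

\begin{lemm}\label{Lie}
Let $c$ be a proper smooth cocycle for $\cD$. If $G=G_c$ is not discrete, then $\cD$ is standard, and $G$ is a finite index subgroup of the isometry group of $X_0$, acting on $S=\partial X_0$ in the usual way.
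\end{lemm}

\begin{proof}
We first show that $G$ acts properly on triples of distinct points. Let $h_n\in G$ and let $\tau_n$ be triples such that $\tau_n$ and $h_n\tau_n$ stay in a compact set. Suppose that $(h_n)$ is not equicontinuous. After extraction there are $\xi_n$ and $x_n$ with a common limit, such that $h_n\xi_n$ and $h_nx_n$ stay apart. We may assume that two points $\eta_n,y_n$ of $\tau_n$ stay away from this limit. By Lemma \ref{Pole},
\[b_c(\xi_n,\eta_n;x_n,y_n)=u(\xi_n,x_n)+u(\eta_n,y_n)-u(\xi_n,y_n)-u(\eta_n,x_n)\longrightarrow+\infty.\]
After applying $h_n$ the first two terms are bounded, and $u$ is bounded from below. So the same cross-ratio is bounded from above, which is absurd. This also applies to $h_n^{-1}$, and Ascoli's theorem gives properness.

It follows that $G$ is locally compact, and that the image of $\Gamma$ is discrete and cocompact in it. By Proposition \ref{Analytic} and the Bochner--Montgomery theorem, $G$ is a Lie group acting smoothly. Its identity component $G_0$ is non-trivial.

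Let $A$ be a closed amenable normal subgroup of $G$. The set of $A$-invariant probability measures on $S$ is non-empty, closed and $\Gamma$-invariant. It contains a Dirac mass by the convergence property, hence all of them by minimality. So $A$ is trivial. Therefore $G_0$ is semisimple, with trivial center and no compact factor.

Take a sequence of $G_0$ which leaves every compact set, and write it $\gamma_nk_n$ with $\gamma_n\in\Gamma$ and $k_n$ bounded. A subsequence converges pointwise to a constant $\xi$, except at one point. The centralizer of $G_0$ must fix $\xi$. It is normal in $G$, so it fixes $\Gamma\xi$ and is trivial.

Thus $G$ embeds with finite index in $\operatorname{Aut}(G_0)$, and acts properly and transitively on the symmetric space $X_0$ of $G_0$. Then $\Gamma$ acts properly and cocompactly on $X_0$, which must have rank one since $\Gamma$ is hyperbolic.

It remains to see that the induced homeomorphism $\varphi:S\to\partial X_0$ is $G$-equivariant. Let $h\in G$ and $\gamma_n\to\xi$. Write $h\gamma_n=\gamma'_nk_n$ with $\gamma'_n\in\Gamma$ and $k_n$ bounded. The convergence property shows that $\gamma'_n\to h\xi$. Applying both sides to a point of $X_0$ and taking the limit, we get $h\varphi(\xi)=\varphi(h\xi)$. An equivariant homeomorphism between two smooth transitive actions is a diffeomorphism.
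\end{proof}

Under the hypothesis of Lemma \ref{Flow}, one Lie group thus acts smoothly and transitively for both $\cD$ and $\cD'$. So these structures are equal and standard.

\subsection{Comparison of measures}

We now write $L=L_J$ and $L'=L_{J'}$, where $J$, $J'$ are the Jacobian cocycles of $m$, $m'$. By Lemma \ref{Limit},
\begin{equation}\label{Gibbs}
m(\Sh(g))\asymp e^{-L(g)},\qquad\text{hence}\qquad\sum_{|g|=n}e^{-L(g)}\leqslant C.
\end{equation}
With \eqref{Shadow} and quasi-additivity, this gives $m(B_n(x))\asymp e^{-L(g_n(x))}$. In particular $m$ is doubling for the visual metric, and Lebesgue's density theorem holds for visual balls.

The following is a form of the usual dichotomy for Gibbs measures.

\begin{lemm}\label{Dichotomy}
Let $L^*:\Gamma\to\R$ be quasi-additive, with $\sum_{|g|=n}e^{-L^*(g)}\leqslant C$. Put
\[D=L-L^*,\qquad D_n(x)=D(g_n(x)),\qquad Z_n=\sum_{|g|=n}e^{-(L(g)+L^*(g))/2}.\]
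Then $Z_n\asymp\int e^{D_n/2}\,dm$. If $D$ is not bounded from below, then $\sum Z_n<\infty$.
\end{lemm}

\begin{proof}
The first assertion follows from \eqref{Gibbs} and the bounded multiplicity of shadows. In the same way $\int e^{D_n}dm\leqslant C$, so $\liminf D_n<+\infty$ almost everywhere.

There is also a local estimate. Let $k\leqslant n$ and $B=B_k(x)$, and let $5B$ be the concentric ball with five times the radius. For $z\in5B$, the element $g_k(z)$ is at bounded distance from $g_k(x)$. Summing $e^{-L^*(g)}$ over the possible values $g$ of $g_n(z)$ gives
\begin{equation}\label{Martingale}
\int_{5B}e^{D_n}\,dm\leqslant Ce^{-L^*(g_k(x))}\leqslant Ce^{D_k(x)}m(B).
\end{equation}

Assume that $D$ is not bounded from below. We claim that $\inf_nD_n=-\infty$ almost everywhere. Otherwise some set $E=\{\inf_nD_n\geqslant-T\}$ has positive measure. Take a density point $x$ of $E$ and a number $T'$ such that $D_n(x)\leqslant T'$ for infinitely many $n$.

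Let $w\in\Gamma$. For such an $n$, choose $f\in F$ so that $h=g_n(x)fw$ has length $n+|w|+O(1)$. The shadow of $h$ lies in $B_{n-C}(x)$, and fills a proportion of this ball bounded from below in terms of $w$ only. So for large $n$ it contains a point $z\in E$, and
\[-T\leqslant D_{|h|}(z)=D_n(x)+D(w)+O(1).\]
This bounds $D(w)$ from below independently of $w$. The claim follows.

Given $T$, let $A_n=\{\min_{k\leqslant n}D_k\leqslant-T\}$. By the claim $m(A_n)\to1$. By Vitali's covering lemma there are disjoint balls $B=B_k(x)$, with $k\leqslant n$ and $D_k(x)\leqslant-T$, such that the balls $5B$ cover $A_n$. Then \eqref{Martingale} gives $\int_{A_n}e^{D_n}dm\leqslant Ce^{-T}$. The Cauchy--Schwarz inequality, on $A_n$ and on its complement, yields
\[Z_n\leqslant Ce^{-T/2}+C\big(1-m(A_n)\big)^{1/2}.\]
Hence $Z_n\to0$. Quasi-additivity gives $Z_{n+k}\leqslant CZ_nZ_k$, so the decay is exponential.
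\end{proof}

\subsection{End of proof of Theorem \ref{MainRigid}}

The implication (a)$\Rightarrow$(b) is the ergodicity of the geodesic flow of a compact quotient of $X_0$. An ergodic action on a space without atoms is not dissipative, so (b)$\Rightarrow$(c). Condition (d) says that $\ell_J(\gamma)=\ell_{J'}(\gamma^{-1})$, so (d)$\Rightarrow$(a) by Lemmas \ref{Flow} and \ref{Lie}.

Suppose that (d) fails. We shall show that the action is dissipative. Take $L^*(g)=L'(g^{-1})$. Since periods are limits of $L(\gamma^n)/n$, the function $D=L-L^*$ is unbounded. Exchanging the two structures replaces $D(g)$ by $D'(g)=-D(g^{-1})$ and does not change $Z_n$. So Lemma \ref{Dichotomy} applies to $D$ or to $D'$, and $\sum Z_n<\infty$. By its first assertion, applied to both,
\begin{equation}\label{Finite}
\sum_ne^{D_n(x)}+\sum_ne^{D'_n(\xi)}<\infty
\end{equation}
for $m'\otimes m$-almost every $(\xi,x)$.

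Let $K$ be a compact subset of $S^{(2)}$ which meets every orbit, and let $z=(\xi,x)\in K$. If $g^{-1}z\in K$, then $g$ is at bounded distance from a geodesic joining $\xi$ to $x$. Hence it is at bounded distance from some $g_n(x)$ or some $g_n(\xi)$. In the first case
\[J(g^{-1},x)=L(g)+O(1),\qquad J'(g^{-1},\xi)=-L'(g^{-1})+O(1),\]
so the Jacobian of $g^{-1}$ at $z$ is comparable to $e^{D_n(x)}$. In the second case it is comparable to $e^{D'_n(\xi)}$.

By \eqref{Finite}, the sum of these Jacobians is finite for almost every $z\in K$. Their maximum is then attained, finitely many times. The set of the $z\in K$ for which the sum is finite and the maximum is attained at $g=1$ meets almost every orbit in a finite non-empty set. So (c) fails, and the theorem is proved.

\subsection{End of proof of Theorem \ref{MainAnalytic}}

The first assertion is Proposition \ref{Analytic} for $c=J$.

Suppose that $m$ and $m'$ are not mutually singular. There is then a non-zero measure $\nu$ smaller than both. Taking $L^*=L'$, we have
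\[Z_n\asymp\sum_{|g|=n}\sqrt{m(\Sh(g))\,m'(\Sh(g))}\geqslant\nu(S)>0.\]
By Lemma \ref{Dichotomy}, applied in both orders, $L-L'$ is bounded. Hence $\ell_J=\ell_{J'}$, and $b_J=b_{J'}$ by Lemma \ref{Periods}. The two structures thus have the same functions $f_{\xi\eta}$, up to constants. These functions are smooth for both structures and provide charts for each, so $\cD=\cD'$. This last step is the matching functions argument of Gogolev and Rodriguez Hertz \cite{GRH}.

\subsection{End of proof of Theorem \ref{MainMetric}}

If $M$ is locally symmetric, the projective compactification \cite{K1,K2} has the required properties.

Conversely, let $\Gamma=\pi_1(M)$. For each $\gamma$ the function $\log(\rho\circ\gamma/\rho)$ extends smoothly to the boundary, and these extensions form a smooth cocycle $c$. For $x\in U_{R_0}(\gamma)$ and $z\in X$ close to $x$, we have $d(o,\gamma z)-d(o,z)=d(o,\gamma o)+O(1)$. Therefore
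\[L_c(\gamma)=\kappa\,d(o,\gamma o)+O(1).\]
So $c$ is proper, and $\ell_c(\gamma)=\ell_c(\gamma^{-1})$ is $\kappa$ times the length of the closed geodesic of $M$ associated with $\gamma$. Lemmas \ref{Flow} and \ref{Lie} apply with $c'=c$. They give a closed locally symmetric manifold $M_0=\Gamma\backslash X_0$.

Let $H$ be the stabilizer in $G_c$ of a pair $(y,\eta)\in S^{(2)}$. For $h\in H$, the number $b_c(y,\eta;hx,x)$ does not depend on $x$, since $h$ preserves $b_c$. It defines a continuous homomorphism $H\to\R$. This homomorphism vanishes on compact subgroups, so it is proportional to the translation along the geodesic of $X_0$ from $\eta$ to $y$. The factor does not depend on the pair, because $G_c$ is transitive on $S^{(2)}$.

On the other hand, the definition of $u$ gives
\[b_c(\gamma^+,\gamma^-;\gamma x,x)=c(\gamma,\gamma^-)-c(\gamma,\gamma^+)=\ell_c(\gamma^{-1})+\ell_c(\gamma).\]
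Hence, after rescaling $M_0$, the manifolds $M$ and $M_0$ have the same marked length spectrum. In dimension at least $3$, a closed negatively curved manifold with the marked length spectrum of a locally symmetric one is isometric to it. This is Hamenst\"adt's theorem \cite{Ham}, which relies on \cite{BCG} (see \cite{Ruan} for the octonionic case). It completes the proof.

\subsection{Proof of Corollary \ref{CoroFlow}}

Let $\Gamma$ be the fundamental group of the negatively curved manifold. It is also that of its unit tangent bundle, since $d\geqslant2$. In the universal cover, the orbit equivalence identifies the space of orbits of $\phi$ with $S^{(2)}$, and each space of weak leaves with $S$. The two foliations give invariant smooth structures $\cD$ and $\cD'$ on $S$, and the space of orbits carries their product.

Consider two orbits issued from a fixed local unstable disc, with endpoints $x$ and $y$. They stay close during a time at least proportional to $(x|y)$, up to a constant. So their initial points are exponentially close. This is the H\"older condition for $\cD$, and reversing time gives it for $\cD'$.

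The flow preserves a volume, so its linearized Poincar\'e maps have determinant $\pm1$. This is condition (d), and both structures are standard. The universal covers of $\phi$ and of the geodesic flow of $\Gamma\backslash X_0$ are then two principal $\R$-bundles over the same smooth $\Gamma$-manifold $S^{(2)}$.

The rest is a classical averaging argument. The fibres are affine lines, so a partition of unity gives a smooth equivariant map $h$ from the first bundle to the second, over the identity. It is a quasi-isometry, and it sends the positive end of each fibre to the positive end. So for large $T$ the point $h(\phi_Tz)$ is strictly above $h(z)$, for all $z$. The map
\[z\longmapsto\frac1T\int_0^Th(\phi_tz)\,dt\]
then has positive derivative along the fibres. It is an equivariant diffeomorphism, and gives the smooth orbit equivalence.

\begin{thebibliography}{99}

\bibitem{Arnold} V.~I. Arnold, \emph{Geometrical methods in the theory of ordinary differential equations}, Springer, 1988.

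\bibitem{AL} G.~Arzhantseva and I.~Lysenok, Growth tightness for word hyperbolic groups, \emph{Math. Z.} 241 (2002).

\bibitem{BFL} Y.~Benoist, P.~Foulon and F.~Labourie, Flots d'Anosov \`a distributions stable et instable diff\'erentiables, \emph{J. Amer. Math. Soc.} 5 (1992).

\bibitem{BCG} G.~Besson, G.~Courtois and S.~Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, \emph{Geom. Funct. Anal.} 5 (1995).

\bibitem{Browder} F.~E. Browder, Real analytic functions on product spaces and separate analyticity, \emph{Canad. J. Math.} 13 (1961).

\bibitem{Furman} A.~Furman, Mostow--Margulis rigidity with locally compact targets, \emph{Geom. Funct. Anal.} 11 (2001).

\bibitem{Ghys} \'E.~Ghys, Rigidit\'e diff\'erentiable des groupes fuchsiens, \emph{Publ. Math. IH\'ES} 78 (1993).

\bibitem{GH} \'E.~Ghys and P.~de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.

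\bibitem{GRH} A.~Gogolev and F.~Rodriguez Hertz, Smooth rigidity for very non-algebraic expanding maps, \emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem{GT} M.~Gromov and W.~Thurston, Pinching constants for hyperbolic manifolds, \emph{Invent. Math.} 89 (1987).

\bibitem{Ham} U.~Hamenst\"adt, Cocycles, symplectic structures and intersection, \emph{Geom. Funct. Anal.} 9 (1999).

\bibitem{HP} M.~Hirsch and C.~Pugh, Smoothness of horocycle foliations, \emph{J. Differential Geom.} 10 (1975).

\bibitem{Kaimanovich} V.~Kaimanovich, Double ergodicity of the Poisson boundary and applications to bounded cohomology, \emph{Geom. Funct. Anal.} 13 (2003).

\bibitem{K1} B.~Kloeckner, On differentiable compactifications of the hyperbolic space, \emph{Transform. Groups} 11 (2006).

\bibitem{K2} B.~Kloeckner, Almost homogeneous manifolds with boundary, arXiv:0804.2360.

\bibitem{K3} B.~Kloeckner, Symmetric spaces of higher rank do not admit differentiable compactifications, arXiv:0912.0814.

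\bibitem{Ledrappier} F.~Ledrappier, Structure au bord des vari\'et\'es \`a courbure n\'egative, \emph{S\'emin. Th\'eor. Spectr. G\'eom.} 13 (1995).

\bibitem{MZ} D.~Montgomery and L.~Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{Cannon} OpenAI, A modulus proof of Cannon's conjecture, preprint, 2026.

\bibitem{Katok} OpenAI, Entropy equality and local symmetry in negative curvature, preprint, 2026.

\bibitem{Otal} J.-P. Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative, \emph{Rev. Mat. Iberoamericana} 8 (1992).

\bibitem{Potrie} R.~Potrie, Anosov flows in dimension 3: an outside look, arXiv:2410.06637.

\bibitem{Ruan} Y.~Ruan, The Cayley hyperbolic space and volume entropy rigidity, \emph{Math. Z.} 306 (2024).

\bibitem{Yue} C.~Yue, Smooth rigidity of rank-1 lattice actions on the sphere at infinity, \emph{Math. Res. Lett.} 2 (1995).

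\end{thebibliography}

\end{document}
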